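\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{known}{Theorem (Endo--Liu \cite{EL1,EL2})}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\title{The second Dirichlet eigenvalue is simple on every non-equilateral\\ spherical, Euclidean or hyperbolic triangle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Endo and Liu showed by verified computation that the second Dirichlet eigenvalue of a non-equilateral Euclidean triangle is simple. We prove this for geodesic triangles of every size in the sphere, the plane and the hyperbolic plane, without computer assistance. We also locate the nodal line: it joins the two longest sides, unless the two shortest sides are equal, in which case it is the axis of symmetry. In the plane we determine the gap between the second and third eigenvalues up to universal constant factors. The proof rests on counting the sign changes of the density in Hadamard's formula.
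\end{abstract}

\section{Introduction}

Multiple eigenvalues of triangles are expected to occur at isolated shapes, the ``diabolical points'' of Berry and Wilkinson \cite{BW}. Laugesen and Siudeja predicted that the second eigenvalue has only one such shape.

\begin{conj}[Conjecture 6.47 of \cite{Henrot}]\label{conj}
If a Euclidean triangle is not equilateral, then its Dirichlet eigenvalues satisfy $\lambda_2<\lambda_3$.
\end{conj}

\begin{known}
Conjecture \ref{conj} is true.
\end{known}

Their proof treats collapsing triangles in \cite{EL1} and all others in \cite{EL2}. Both parts depend on interval arithmetic and on the flat geometry.

Let $M$ be one of $\mathbb S^2$, $\mathbb R^2$, $\mathbb H^2$. A \emph{triangle} in $M$ is the interior of the convex hull of three points that do not lie on one geodesic. No further restriction is placed on its size or angles. Our main result is the following.

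\begin{theorem}\label{thm:simple}
The second Dirichlet eigenvalue of a triangle in $M$ is double if the triangle is equilateral, and simple otherwise.
\end{theorem}

We obtain it together with a description of the eigenfunction.

\begin{theorem}\label{thm:nodal}
Let $T$ be a non-equilateral triangle in $M$, and let $u$ be its second eigenfunction.
\begin{description}
\item[(i)] If $T$ has a unique shortest side, then the nodal set of $u$ is a simple arc, and it joins interior points of the other two sides. If those two sides are equal, then $u$ is even about the axis of $T$.
\item[(ii)] If $T$ has two shortest sides, then $u$ is odd about the axis of $T$, and this axis is the nodal set.
\end{description}
\end{theorem}

In particular, the nodal line of a scalene triangle never meets a vertex. In the plane, simplicity can be made quantitative, with the optimal order both near the equilateral triangle and under collapse.

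\begin{theorem}\label{thm:gap}
There is a universal constant $K$ such that every Euclidean triangle with longest side $d$, shortest side $a$ and smallest height $w$ satisfies
\[
K^{-1}\,\frac{d-a}{d^{5/3}\,w^{4/3}}\;\le\;\lambda_3-\lambda_2\;\le\;K\,\frac{d-a}{d^{5/3}\,w^{4/3}} .
\]
\end{theorem}

Several earlier works concern the second eigenfunction. For convex plane domains, Lin \cite{Lin} bounded the multiplicity by two, and Melas \cite{Melas} and Alessandrini \cite{Al} proved that the nodal line reaches the boundary. Chen, Long and Zhang \cite{CLZ} recently extended both facts to simply connected plane domains. Jerison \cite{Jer} located the nodal line in long convex domains. For isosceles Euclidean triangles, the parities in Theorem \ref{thm:nodal} were observed numerically in \cite[Observation 1.6]{LS}; they can also be deduced from \cite{EL1,EL2} by continuity. For the Neumann problem on triangles, see \cite{JM,CGY} in the plane and \cite{SWX} in curved spaces. We know of no earlier proof of Theorem \ref{thm:simple} in nonzero curvature, or of Theorem \ref{thm:nodal} for general scalene triangles in any curvature.

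\medskip

We never estimate $\lambda_2$ and $\lambda_3$ separately in proving Theorems \ref{thm:simple} and \ref{thm:nodal}. Instead, we fix the value of $\lambda_2$ and study the set of triangles $ABC$ with a second eigenfunction whose leading coefficient at $A$ vanishes. This set contains every triangle with a multiple second eigenvalue. We show that it is a union of curves, along which
\begin{equation}\label{eq:F}
F:=|BC|-|CA|-|AB|
\end{equation}
is strictly monotone. A triangle with a double eigenvalue is always the \emph{initial} point of such a curve. If $BC$ were the unique shortest side of that triangle, then the curve would be trapped in a compact set with nowhere to end.

Some of the ingredients have precedents. Lin \cite{Lin} played the sign changes of a normal derivative against an integral identity. The nondegeneracy in Lemma \ref{lem:double} is an instance of Arnold's transversality condition, as formulated by Colin de Verdi\`ere \cite{CdV}. Following corner coefficients through the space of triangles is central to the work of Judge and Mondal \cite{JM}. Recovering such a coefficient from a dual singular solution is a classical device \cite{Gr}. The collapsing limit in Theorem \ref{thm:gap} is that of \cite{FS,OB}; we reprove it with the uniformity that we need. No result of \cite{EL1,EL2} is used.

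\medskip

Section \ref{sec:pre} fixes notation and recalls the variation formulas. Section \ref{sec:local} constructs the curves just described. Theorems \ref{thm:simple} and \ref{thm:nodal} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:gap} in Section \ref{sec:gap}. Section \ref{sec:concl} lists what remains open. The appendix contains two lemmas on degenerating triangles.

\section{Preliminary}\label{sec:pre}

Let $\kappa\in\{1,0,-1\}$ be the curvature of $M$. Put $\sn r=\sin r,\ r,\ \sinh r$ in the three cases, and $\cs=\sn'$. Let $L=\pi$ if $\kappa=1$, and $L=\infty$ otherwise. A triangle $T=ABC$ has angles $\alpha,\beta,\gamma<\pi$ and opposite sides $a,b,c<L$, so that $F=a-b-c$. Labelled triangles modulo isometry form a three-dimensional manifold $\cT$. Both $(a,b,c)$ and $(\alpha,b,c)\in(0,\pi)\times(0,L)^2$ are global coordinates on it.

The Dirichlet eigenvalues of $T$ are $\lambda_1<\lambda_2\le\lambda_3\le\cdots$. They decrease strictly when $T$ is enlarged. They tend to infinity as the inradius $\rho$ tends to zero: apply the one-dimensional Poincar\'e inequality along the perpendiculars to the nearest side, which have length at most $\rho$.

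\subsection{Deformations of a triangle}

When the vertices move, the outward normal velocity $V$ of each side is a Jacobi field, that is, $V''+\kappa V=0$. It is determined by its two endpoint values. We list these values in the order of the path $A\to B\to C\to A$:
\[
V_1,V_2\ \text{ on }AB,\qquad V_3,V_4\ \text{ on }BC,\qquad V_5,V_6\ \text{ on }CA .
\]
They can be prescribed arbitrarily, so the normal velocities form a six-dimensional space $\cJ$. The cotangent space of $\cT$ at $T$ consists of the linear forms on $\cJ$ that vanish on the velocities of rigid motions.

Suppose that $V_i$ and $V_j$ are the two values at a vertex of angle $\vartheta$. The motion of this vertex lengthens the side carrying $V_i$ at the rate $(V_j+V_i\cos\vartheta)/\sin\vartheta$. The rate of change of $\vartheta$ is the sum of the derivatives of $V$ along the two sides, taken away from the vertex. Hence
\begin{gather}
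dF=-\cot\tfrac\alpha2\,(V_1+V_6)+\tan\tfrac\beta2\,(V_2-V_3)+\tan\tfrac\gamma2\,(V_5-V_4),\label{eq:dF}\\
d\beta=\frac{V_1-V_2\cs c}{\sn c}+\frac{V_4-V_3\cs a}{\sn a},\qquad
d\gamma=\frac{V_3-V_4\cs a}{\sn a}+\frac{V_6-V_5\cs b}{\sn b}.\label{eq:dangle}
\end{gather}

\begin{dfn}
A linear form $\omega(V)=\sum\omega_iV_i$ is \emph{admissible} if
\[
\omega_1<0<\omega_2,\qquad \min(\omega_3,\omega_4)<0,\qquad \omega_5>0>\omega_6 .
\]
\end{dfn}

By \eqref{eq:dF}, the form $dF$ is admissible at every triangle. If $\kappa\le0$, then $\cs>0$, and \eqref{eq:dangle} shows that $dF-t\,d\beta$ and $dF-t\,d\gamma$ are admissible for all $t\ge0$.

For an integrable function $q$ on $\partial T$, define the linear form
\[
\langle q\rangle(V):=\int_{\partial T}qV\,ds\qquad(V\in\cJ).
\]

\subsection{Solutions near the boundary}

Let $\phi\not\equiv0$ solve $(\Delta+\lambda)\phi=0$ in $T$ and vanish on the open sides. We write $\sigma_\phi$ for its \emph{inward} normal derivative. By odd reflection and unique continuation, $\sigma_\phi$ is real analytic and not identically zero on each open side.

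Take polar coordinates $(r,\theta)$ at $A$ with $0<\theta<\alpha$ in $T$, and put $\nu=\pi/\alpha>1$. If $\phi$ belongs to $H^1$ near $A$, then for small $r$
\[
\phi=\sum_{n\ge1}k_nR_n(r)\sin n\nu\theta,\qquad
R_n''+\frac{\cs r}{\sn r}R_n'+\Bigl(\lambda-\frac{n^2\nu^2}{\sn^2r}\Bigr)R_n=0,\qquad R_n\sim r^{n\nu}.
\]
We write $k_A(\phi):=k_1$, and we define $k_B$ and $k_C$ likewise. If $k_n$ is the first nonzero coefficient, then $r^{-n\nu}\phi(r,\cdot)\to k_n\sin n\nu\theta$ in $C^1[0,\alpha]$. There are therefore two cases.
\begin{itemize}
\item If $k_A(\phi)\ne0$, then $\phi$ and $\sigma_\phi$ have the sign of $k_A(\phi)$ near $A$.
\item If $k_A(\phi)=0$, then $\phi=O(r^{2\nu})$ and $\sigma_\phi=O(r^{2\nu-1})$. Moreover, $\phi$ is positive on some short segment issuing from $A$ into $T$, and negative on another.
\end{itemize}
In both cases $\sigma_\phi$ is bounded near $A$. For $\chi\in C_c^\infty(0,r_0)$, where the sector of radius $r_0$ at $A$ lies in $T$, we have
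\begin{equation}\label{eq:kA}
\int_T\chi(r)\sin(\nu\theta)\,\phi=N\,k_A(\phi),\qquad N:=\frac\alpha2\int\chi R_1\sn r\,dr .
\end{equation}
Thus $k_A$ depends continuously on the triangle and the eigenfunction, and smoothly along smooth families.

\subsection{Hadamard's formula}

In the projective model of $M$, triangles are Euclidean triangles. Affine maps pull their Laplacians back to a smooth family of operators with smooth coefficients on one fixed triangle. By convexity, these operators have the common domain $H^2\cap H^1_0$ \cite[Theorem 3.2.1.2]{Gr}. Hence the spectral subspace of an isolated group of eigenvalues depends smoothly on the triangle.

Let $T_t$ be a smooth family with $T_0=T$ and normal velocity $V$. Let $u_t\in H^2\cap H^1_0(T_t)$ be a smooth family with $(-\Delta-\lambda)u_t=tf+o(t)$, and put $u=u_0$. The derivative $u'=\partial_tu_t|_{t=0}$, taken at fixed points of $M$, lies in $H^1(T)$. It satisfies $(-\Delta-\lambda)u'=f$ in $T$ and $u'=V\sigma_u$ on $\partial T$. Green's formula gives
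\begin{equation}\label{eq:green}
\int_Tu'\,(-\Delta-\lambda)\phi=\langle\sigma_u\sigma_\phi\rangle(V)+\int_Tf\phi\qquad(\phi\in H^2\cap H^1_0(T)).
\end{equation}

We record two standard consequences; compare \cite{Rou}. First, if $u$ and $v$ are eigenfunctions with the same eigenvalue, then $\langle\sigma_u\sigma_v\rangle$ vanishes on rigid motions, for which $f=0$. It is therefore a covector on $\cT$. Second, let $(u_i)$ be a smooth orthonormal basis of the spectral subspace that continues an eigenspace of $T$, and let $(H_{ij})$ be the matrix of $-\Delta$ in this basis. Taking $\phi=u_j$ in \eqref{eq:green}, we find at $T$
\begin{equation}\label{eq:had}
dH_{ij}=-\langle\sigma_{u_i}\sigma_{u_j}\rangle .
\end{equation}
For a simple eigenvalue this reads $d\lambda=-\langle\sigma_u^2\rangle$.

\section{Triangles with a vanishing corner coefficient}\label{sec:local}

Fix a number $\Lambda$ that is the second eigenvalue of some triangle in $M$, and define
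\[
\Sigma:=\{T\in\cT:\ \lambda_2(T)=\Lambda,\ \text{and $k_A(u)=0$ for some second eigenfunction $u\ne0$}\}.
\]
The set $\Sigma$ is closed in $\cT$. It contains every triangle for which $\lambda_2=\Lambda$ is multiple. In this section we determine its local structure.

\subsection{Variation of the corner coefficient}

Let $R_-$ be a solution of the radial equation for $n=1$ with $R_-\sim r^{-\nu}$, and put $S=R_-(r)\sin\nu\theta$.

\begin{lemma}\label{lem:P}
Suppose that $T\in\Sigma$ and that $\Lambda$ is simple on $T$, with normalized eigenfunction $u$. There is a solution $P$ of $(\Delta+\Lambda)P=0$ in $T$, vanishing on the open sides, such that $P$ is $H^2$ away from $A$, $P-S$ is $H^2$ near $A$, and
\[
\pi\,dk_A=\langle\sigma_u\sigma_P\rangle\quad\text{at }T.
\]
Here $k_A$ is evaluated on the smooth family of normalized second eigenfunctions that continues $u$.
\end{lemma}

\begin{proof}
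Let $\zeta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\eps$, put $S_\eps=\zeta(r/\eps)S$. Then
\[
g_\eps:=(\Delta+\Lambda)S_\eps=\chi_\eps(r)\sin\nu\theta,\qquad
\operatorname{supp}\chi_\eps\subset[\eps,2\eps],\qquad |\chi_\eps|+\eps|\chi_\eps'|=O(\eps^{-\nu-2}).
\]
The Wronskian $\sn r\,(R_-R_1'-R_1R_-')$ equals $2\nu$. Integration by parts therefore shows that $N=\alpha\nu=\pi$ in \eqref{eq:kA} for $\chi=\chi_\eps$. In particular, $\int g_\eps u=\pi k_A(u)=0$.

Fix a small $\eps_0$. By the Fredholm alternative, $(-\Delta-\Lambda)P_0=g_{\eps_0}$ has a solution $P_0\in H^2\cap H^1_0$. Put $P=S_{\eps_0}+P_0$, and add a multiple of $u$ so that $\int uP=0$. For every small $\eps$,
\[
P_\eps:=P-S_\eps\in H^2\cap H^1_0,\qquad(-\Delta-\Lambda)P_\eps=g_\eps .
\]

Now deform $T$ with velocity $V$, and denote $t$-derivatives at $t=0$ by a dot. On $T_t$, define $g_{\eps,t}=\chi_\eps(r_t)\sin\nu_t\theta_t$ with the polar coordinates of $T_t$. Differentiate \eqref{eq:kA}, using $k_A(u)=0$ and $u|_{\partial T}=0$. Then apply \eqref{eq:green} with $f=\dot\lambda_2u$ and $\phi=P_\eps$. This gives
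\[
\pi\dot k_A=\int_T\dot g_\eps u+\int_Tg_\eps u'
=\int_T\dot g_\eps u+\langle\sigma_u\sigma_{P_\eps}\rangle(V)+\dot\lambda_2\int_TuP_\eps .
\]
On the support of $g_\eps$ we have $\dot r=O(1)$ and $\dot\theta=O(1/\eps)$, so $\dot g_\eps=O(\eps^{-\nu-3})$. Since $u=O(r^{2\nu})$, the first term on the right is $O(\eps^{\nu-1})$. Near $A$ we have $\sigma_u\sigma_{P_\eps}=O(r^{\nu-2})$ and $uP_\eps=O(r^\nu)$, uniformly in $\eps$. As $\nu>1$, we may let $\eps\to0$ by dominated convergence.
\end{proof}

\subsection{Counting sign changes}

Order $\partial T\setminus\{A\}$ along the path $A\to B\to C\to A$. We say that a function \emph{shows the pattern} $(-,+,-)$ if it takes these strict signs at three points of the open sides, in this order. Other patterns are defined in the same way. The first lemma is a form of the variation diminishing property of moments.

\begin{lemma}\label{lem:many}
Let $q$ be integrable on $\partial T$, and continuous and not identically zero on each open side. If $\langle q\rangle=t\omega$ with $\omega$ admissible and $t\ge0$, then $q$ shows the pattern $(-,+,-,+,-)$.
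\end{lemma}

\begin{proof}
Suppose that $q$ does not show $(-,+)$ on $AB$. Then there is a point of the closed side $AB$ such that $q\ge0$ before it and $q\le0$ after it. Since $c<L$, some Jacobi field $V$ on $AB$ is positive before this point and negative after it. Extend $V$ by zero on the other sides. Then $\langle q\rangle(V)>0$. On the other hand $V_1\ge0\ge V_2$, so $t\omega(V)\le0$, a contradiction. The same argument shows $(+,-)$ on $CA$.

On $BC$, choose $(V_3,V_4)=(1,0)$ or $(0,1)$ so that $\omega(V)<0$, the other values being zero. This $V$ is positive on the open side, and $\langle q\rangle(V)\le0$. So $q$ is negative somewhere on $BC$.
\end{proof}

The second lemma says that the densities arising from $\lambda_2$ cannot oscillate this much. Call a function \emph{positive at $A$} if it is positive on some short open segment issuing from $A$ into $T$. An eigenfunction with $k_A\ge0$ has this property; in particular, both $u$ and $-u$ have it when $k_A(u)=0$.

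\begin{lemma}\label{lem:few}
Let each of $\phi$ and $\psi$ be either a second eigenfunction of $T$, or a function $xu+yP$ with $y\ne0$ and $u,P$ as in Lemma \ref{lem:P}. If both are positive at $A$, then $\sigma_\phi\sigma_\psi$ does not show the pattern $(-,+,-,+,-)$.
\end{lemma}

\begin{proof}
We first check that $\phi$ has at most two nodal domains. For an eigenfunction this is Courant's theorem. If $\phi=xu+yP$, then $\phi$ has a fixed sign near $A$, so one nodal domain contains all points of $T$ near $A$. Suppose that there are two other nodal domains $D_1$ and $D_2$. For small $\eps$ they are also nodal domains of $\phi-yS_\eps\in H^1_0$. Hence the functions $\phi\mathbf 1_{D_i}$ lie in $H^1_0$ and have Rayleigh quotient $\lambda_2$. A nonzero combination of them is orthogonal to the first eigenfunction, and so it is a second eigenfunction. It vanishes near $A$, which contradicts unique continuation.

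Next suppose that $\sigma_\phi$ shows $(-,+,-)$ at points $x_1,x_2,x_3$. The sets $\{\phi>0\}$ and $\{\phi<0\}$ are connected. We can thus join $A$ to $x_2$ through the first and $x_1$ to $x_3$ through the second. These are disjoint curves in a disc with interlaced endpoints, which is impossible.

Consequently, there is an interval $I_\phi$ of the path, possibly empty, such that $\sigma_\phi\le0$ on $I_\phi$ and $\sigma_\phi\ge0$ elsewhere. The same holds for $\psi$. The product $\sigma_\phi\sigma_\psi$ is nonpositive on the symmetric difference of $I_\phi$ and $I_\psi$, and nonnegative elsewhere. This symmetric difference is a union of at most two intervals, so the pattern cannot occur.
\end{proof}

\subsection{Local structure of $\Sigma$}

\begin{lemma}\label{lem:simple}
Suppose that $T\in\Sigma$ and that $\Lambda$ is simple on $T$. Then $\Sigma$ is a smooth curve near $T$, and no admissible covector vanishes on its tangent line at $T$.
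\end{lemma}

\begin{proof}
Near $T$, the set $\Sigma$ is given by $\lambda_2=\Lambda$ and $k_A=0$. It suffices to show that $d\lambda_2$, $dk_A$ and any admissible covector $\omega$ are linearly independent. Otherwise $x\,d\lambda_2+y\,dk_A=t\omega$, with $(x,y)\ne(0,0)$ and $t\ge0$. By \eqref{eq:had} and Lemma \ref{lem:P},
\[
\langle\sigma_u\sigma_\phi\rangle=t\omega,\qquad\text{where }\ \phi=-xu+\frac y\pi P\not\equiv0 .
\]
One of $\pm\phi$ is positive at $A$, and both of $\pm u$ are. Since $\sigma_u\sigma_\phi=\sigma_{-u}\sigma_{-\phi}$, Lemma \ref{lem:few} applies to this product. That contradicts Lemma \ref{lem:many}.
\end{proof}

\begin{lemma}\label{lem:double}
Suppose that $\lambda_2(T)=\Lambda$ is multiple. Then its multiplicity is two. The spectral subspace of $\lambda_2,\lambda_3$ has, near $T$, a smooth orthonormal basis for which $(H_{11},H_{12},H_{22})$ are local coordinates on $\cT$, and
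\begin{equation}\label{eq:ray}
\Sigma=\{H_{11}=\Lambda,\ H_{12}=0,\ H_{22}\ge\Lambda\},\qquad \frac{\partial F}{\partial H_{22}}>0\qquad\text{near }T.
\end{equation}
\end{lemma}

\begin{proof}
Let $u,v$ be any orthonormal second eigenfunctions with $k_A(u)=0$. For $(x,y,z)\ne0$, put
\[
q=x\sigma_u^2+y\sigma_u\sigma_v+z\sigma_v^2 .
\]
We claim that
\begin{equation}\label{eq:claim}
\langle q\rangle=t\,dF\ \text{ with }t\ge0\qquad\Longrightarrow\qquad z\,k_A(v)^2<0 .
\end{equation}
A nonzero real binary quadratic form is either definite or a product of two nonzero linear forms. In either case $q$ does not vanish identically on any side. By Lemma \ref{lem:many}, $q$ shows the pattern $(-,+,-,+,-)$, so the form is not definite. Thus $q=\sigma_\phi\sigma_\psi$ with nonzero $\phi,\psi\in\operatorname{span}\{u,v\}$, and $k_A(\phi)k_A(\psi)=z\,k_A(v)^2$. Suppose that this number is nonnegative. After changing both signs if necessary, $\phi$ and $\psi$ are positive at $A$. This contradicts Lemma \ref{lem:few} and proves \eqref{eq:claim}.

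Applying \eqref{eq:claim} with $t=0$ to both $q$ and $-q$, we see that $(x,y,z)\mapsto\langle q\rangle$ is injective. It is therefore an isomorphism onto the three-dimensional cotangent space. Hence $dF=\langle q\rangle$ for some $(x,y,z)$, and \eqref{eq:claim} gives
\[
k_A(v)\ne0,\qquad z<0 .
\]
Since $u$ and $v$ were arbitrary, the kernel of $k_A$ on the eigenspace is a line. The multiplicity is thus two.

Fix a nonzero $\chi\ge0$ in \eqref{eq:kA}, supported so near $0$ that $N>0$. For $T'$ near $T$, the left side of \eqref{eq:kA} defines a nonzero functional $\ell$ on the spectral subspace of $\lambda_2(T'),\lambda_3(T')$, which depends smoothly on $T'$. Continue $(u,v)$ to a smooth orthonormal basis $(u_1,u_2)$ with $\ell(u_1)=0$. By \eqref{eq:had} and the isomorphism above, $(H_{11},H_{12},H_{22})$ are local coordinates, and at $T$
\[
dF=-x\,dH_{11}-y\,dH_{12}-z\,dH_{22}.
\]
So $\partial F/\partial H_{22}=-z>0$. Finally, an eigenfunction in this subspace has $k_A=0$ exactly when it is a multiple of $u_1$. Hence $T'\in\Sigma$ exactly when $u_1$ is an eigenvector for the smaller eigenvalue of $(H_{ij})$ and this eigenvalue is $\Lambda$. This is \eqref{eq:ray}.
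\end{proof}

We collect these facts in one statement.

\begin{theorem}\label{thm:curve}
The set $\Sigma$ is a closed one-dimensional submanifold with boundary of $\cT$. Its boundary points are exactly the triangles on which $\lambda_2=\Lambda$ is multiple. Each connected component $\Gamma$ has the following properties.
\begin{description}
\item[(i)] $F$ is injective on $\Gamma$ and has no maximum there.
\item[(ii)] $F$ attains a minimum at $T\in\Gamma$ if and only if $\lambda_2(T)$ is multiple.
\item[(iii)] If $\kappa\le0$, then $\beta$ and $\gamma$ are nonincreasing functions of $F$ on $\Gamma$.
\end{description}
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:simple} and \ref{lem:double}, $F$ has no critical point on $\Sigma$, and it increases away from each boundary point. This gives (i) and (ii). For (iii), let $\xi$ be tangent to $\Gamma$ at an interior point, with $dF(\xi)=1$. Lemma \ref{lem:simple} gives $1-t\,d\beta(\xi)\ne0$ for every $t\ge0$. Hence $d\beta(\xi)\le0$, and likewise $d\gamma(\xi)\le0$.
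\end{proof}

\section{Proof of Theorems \ref{thm:simple} and \ref{thm:nodal}}\label{sec:proof}

We keep $\Lambda$ and $\Sigma$ as above. Since $\Lambda$ is arbitrary, each conclusion holds for all triangles. The proof has four steps.
\begin{description}
\item[Step 1:] Show that $\lambda_2$ is double on equilateral triangles.
\item[Step 2:] Find the isosceles triangles in $\Sigma$.
\item[Step 3:] Follow $\Sigma$ in the direction of increasing $F$, which proves Theorem \ref{thm:simple}.
\item[Step 4:] Follow $\Sigma$ in the opposite direction, which proves Theorem \ref{thm:nodal}.
\end{description}

\subsection{Step 1: Equilateral triangles}

Consider the equilateral triangle of side $s$. Let $\mu'(s)$ be the second eigenvalue on the functions that are invariant under its rotations. Let $\mu(s)$ be the lowest eigenvalue on their orthogonal complement. The eigenspace of $\mu(s)$ in this complement is a sum of copies of the two-dimensional irreducible representation of the symmetry group. Both numbers are continuous in $s$, and $\lambda_2=\min(\mu,\mu')$.

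Equality $\mu=\mu'$ would give multiplicity at least three, which Lemma \ref{lem:double} excludes. In the plane, Lam\'e's formulas \cite{McC} give $\mu=112\pi^2/(9s^2)<\mu'=192\pi^2/(9s^2)$. By rescaling, $\mu<\mu'$ for small $s$ in each geometry, and hence for all $s$. So $\lambda_2$ is double, and its eigenspace contains a function that is odd about the axis through $A$. This function spans the kernel of $k_A$.

There is exactly one equilateral triangle $T_\Lambda$ with $\lambda_2=\Lambda$. Indeed, $\lambda_2$ is continuous and strictly decreasing in $s$, and it tends to infinity as $s\to0$. Moreover, every triangle is contained in an equilateral one. To see this when $\kappa=\pm1$, note that its closure lies in an open hemisphere or an open ideal triangle, and that these are exhausted by equilateral triangles.

\subsection{Step 2: Isosceles triangles}

Let $\cI=\{T\in\cT:b=c,\ \lambda_2=\Lambda\}$. Describe the triangles with $b=c$ by their half-base $p\in(0,L/2)$ and their height $h\in(0,L)$. The triangle grows with each of $p$ and $h$. So $\lambda_2$ is strictly decreasing in each variable, and it tends to infinity as $h\to0$. It follows that $\cI$ is the graph of a continuous, strictly decreasing function $h(p)$ on an open interval.

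The first variation of length gives $\partial_pb=\cos\beta<1$ and $\partial_hb=\cos(\alpha/2)>0$. Hence both $F=2p-2b$ and $a-b=2p-b$ are strictly increasing in $p$ along $\cI$. In particular, $F$ maps $\cI$ homeomorphically onto an open interval.

Let $\Gamma$ be a component of $\Sigma$ that meets $\cI$. Exchanging the labels $B$ and $C$ preserves $\Sigma$ and $F$, and it maps $\Gamma$ to itself. As $F$ is injective on $\Gamma$, it fixes $\Gamma$ pointwise. Thus $\Gamma\subset\cI$. The interval $F(\Gamma)$ is closed in $F(\cI)$ and has no maximum, so it extends to the right end of $F(\cI)$. Any two such components therefore intersect, and so there is only one. By Step 1 and Theorem \ref{thm:curve}(ii), it starts at $T_\Lambda$. We conclude that
\begin{equation}\label{eq:Gamma0}
\Gamma_0:=\Sigma\cap\cI=\{T:\ a\ge b=c,\ \lambda_2=\Lambda\}
\end{equation}
is a component of $\Sigma$, and that $T_\Lambda$ is the only triangle in $\cI$ with a multiple second eigenvalue.

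The line of second eigenfunctions with $k_A=0$ varies continuously along $\Gamma_0$, and it is invariant under the reflection in the axis. It is odd at $T_\Lambda$, so it is odd on all of $\Gamma_0$. By Courant's theorem, such an eigenfunction does not vanish inside either half of the triangle. This proves Theorem \ref{thm:nodal}(ii), and also shows that
\begin{equation}\label{eq:odd}
a>b=c\quad\Longrightarrow\quad k_B(u)=-k_C(u)\ne0 .
\end{equation}
If $a<b=c$, then $\lambda_2$ is simple and $k_A(u)\ne0$ by \eqref{eq:Gamma0}. Hence $u$ is even.

\subsection{Step 3: Simplicity}

Let $\cC=\{T\in\cT:a\le b,\ a\le c\}$. We claim that
\begin{equation}\label{eq:chamber}
\Sigma\cap\cC=\{T_\Lambda\}.
\end{equation}
A non-equilateral triangle on $\partial\cC$ satisfies $a=b<c$ or $a=c<b$. By Step 2 and \eqref{eq:odd}, with the vertices relabelled, its second eigenvalue is simple and $k_A\ne0$. Thus $\Sigma\cap\partial\cC=\{T_\Lambda\}$.

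Suppose that $T\in\Sigma\cap\cC$ is not equilateral, and let $\Gamma$ be its component. By \eqref{eq:Gamma0}, $\Gamma\ne\Gamma_0$. So $\Gamma$ does not meet $\partial\cC$, and hence $\Gamma\subset\cC$. On the closed set $\Gamma_+=\Gamma\cap\{F\ge F(T)\}$ we have
\[
\max(a,b,c)\le b+c-a\le-F(T).
\]
The inradius is bounded below on $\Sigma$, because $\lambda_2$ is fixed. If $\kappa\le0$, then $\Gamma_+$ is compact, since the sides are bounded above. If $\kappa=1$, then $b+c-a$ is bounded below on $\Gamma_+$, and $\Gamma_+$ is compact by Lemma \ref{lem:sphere}. In both cases $F$ attains a maximum on $\Gamma$, contrary to Theorem \ref{thm:curve}(i). This proves \eqref{eq:chamber}.

Now let $T$ have a multiple second eigenvalue $\Lambda$, and label it so that $a$ is a shortest side. Then $T\in\Sigma\cap\cC$, so $T$ is equilateral. Together with Step 1, this proves Theorem \ref{thm:simple}.\qed

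\subsection{Step 4: The nodal line}

We first show that $\Sigma=\Gamma_0$. Suppose that $\Gamma$ is another component, and take $T\in\Gamma$. By Theorem \ref{thm:simple} and Theorem \ref{thm:curve}(ii), $F$ has no minimum on $\Gamma$. It is therefore enough to show that $\Gamma_-=\Gamma\cap\{F\le F(T)\}$ is compact.

For $\kappa=1$ this follows from Lemma \ref{lem:sphere}, since $b+c-a\ge-F(T)>0$ on $\Gamma_-$. Let $\kappa\le0$. By Theorem \ref{thm:curve}(iii), $\beta$ and $\gamma$ are bounded below on $\Gamma_-$. By \eqref{eq:chamber}, $\alpha>\min(\beta,\gamma)$ there. Thus all three angles stay away from $0$ and $\pi$. The sides are then bounded: in $\mathbb H^2$ by the law of cosines for angles, and in $\mathbb R^2$ because $\lambda_2$ is fixed. As the inradius is bounded below, $\Gamma_-$ is compact.

We have shown that, for a non-equilateral triangle,
\begin{equation}\label{eq:iff}
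k_A(u)=0\quad\Longleftrightarrow\quad a>b=c .
\end{equation}

Consider the set $\{a\le b,\ a<c\}$. It is convex in the coordinates $(a,b,c)$, and hence connected. The product $k_A(u)k_B(u)$, for normalized $u$, is continuous on it. By \eqref{eq:iff} it never vanishes, and by \eqref{eq:odd} it is negative where $a=b$. So it is negative throughout, and the same holds with $B$ and $C$ exchanged. If $a$ is the unique shortest side, we may therefore assume that
\[
k_A(u)>0,\qquad k_B(u)<0,\qquad k_C(u)<0 .
\]
The nodal set then stays away from the vertices, and $\sigma_u$ changes sign on both $AB$ and $CA$.

At an interior critical zero, at least four sectors of alternating signs would meet \cite{Cheng}. The Jordan curve theorem would then give three nodal domains, so there is no such zero. Using odd reflection near the sides, we see that the nodal set in $T$ is a finite union of disjoint loops and arcs, the arcs ending on the open sides. Each of them adds one nodal domain, so there is exactly one. It must end at each point where $\sigma_u$ changes sign. It is therefore an arc from the interior of $AB$ to the interior of $CA$. This completes the proof of Theorem \ref{thm:nodal}.\qed

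\begin{remark}
The theorems can be tested on spherical triangles with $b=c=\pi/2$, for which $a=\alpha$. The eigenvalues are $m(m+1)$, where $m=n\nu+1+2j$ with $n\ge1$ and $j\ge0$. The candidates for $\lambda_2$ are the even mode $m=\nu+3$ and the odd mode $m=2\nu+1$. They coincide only for the octant, and the odd mode is the lower one exactly when $a>b$.
\end{remark}

\section{Proof of Theorem \ref{thm:gap}}\label{sec:gap}

Both sides of the inequalities vanish for equilateral triangles. By scaling we may take $d=1$. We must bound
\[
G:=\frac{w^{4/3}(\lambda_3-\lambda_2)}{d-a}
\]
above and below by positive constants on the non-equilateral triangles.

Near the equilateral triangle, use the coordinates of Lemma \ref{lem:double}. In them,
\[
\lambda_3-\lambda_2=\sqrt{(H_{11}-H_{22})^2+4H_{12}^2}.
\]
This is comparable to the distance from the curve $\{H_{11}=H_{22},\ H_{12}=0\}$. By Theorem \ref{thm:simple}, that curve consists of the equilateral triangles. In the coordinates given by the side lengths, the distance from it is comparable to $d-a$. So $G$ and $1/G$ are bounded near the equilateral triangle.

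At every other triangle, $G$ is continuous, and it is positive by Theorem \ref{thm:simple}. The triangles with $d=1$ and $w\ge w_0>0$ form a compact set, so only sequences with $w\to0$ remain. Along such a sequence, $a\le1/2+o(1)$. By Lemma \ref{lem:thin}, a subsequence of $w^{4/3}(\lambda_3-\lambda_2)$ converges to a finite positive limit. Hence $G$ can tend neither to $0$ nor to $\infty$.\qed

\section{Conclusion}\label{sec:concl}

In each geometry of constant curvature, equilateral triangles are the only ones with a multiple second Dirichlet eigenvalue. For all other triangles, the order of the side lengths determines which sides the nodal line joins and whether it meets a vertex.

The constant in Theorem \ref{thm:gap} comes from a compactness argument, and we have not computed it. We have not treated hyperbolic triangles with ideal vertices. The count in Lemma \ref{lem:few} uses two dimensions, two nodal domains, and the product form of the Dirichlet density in \eqref{eq:had}. The corresponding questions for simplices, higher eigenvalues and Robin conditions are therefore not settled here.

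\appendix

\section{Degenerating triangles}

\begin{lemma}\label{lem:sphere}
Let $\kappa=1$ and $\delta>0$. Then $\Sigma\cap\{b+c-a\ge\delta\}$ is compact.
\end{lemma}

\begin{proof}
Take a sequence $T_n$ in this set. Place $A$ at the north pole, and write $T_n=W_n\cap D_n$. Here $W_n=\{0<\theta<\alpha_n\}$ is a lune, and $D_n$ is an open hemisphere. Passing to a subsequence, we may assume that $(\alpha_n,b_n,c_n)\to(\alpha,b,c)$ and $D_n\to D$. Let $W$ be the lune of angle $\alpha$.

Since the inradius is bounded below, $W\cap D$ contains a disc, and so $\alpha>0$. The triangle inequality gives $b,c\ge\delta/2$. The closed hemisphere $\overline D$ contains the arcs of lengths $b$ and $c$ that run from $A$ along the two edges of $W$. If $\alpha,b,c<\pi$, then $T_n$ converges in $\cT$, as required. We exclude the two remaining cases.

\emph{Case $\alpha=\pi$.} If $b+c\le\pi$, then $a_n\to b+c$, contrary to $b_n+c_n-a_n\ge\delta$. So $\overline D$ contains an arc of the great circle $\partial W$ that is longer than $\pi$. This forces $D=W$.

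\emph{Case $\alpha<\pi$ and $\max(b,c)=\pi$.} Now $\overline D$ contains both poles, so it is a union of meridians. These include the two edges of $W$. Hence $W\subset D$.

In both cases $T_n\subset W_n$, and each compact subset of $W$ eventually lies in $T_n$. The min-max principle gives $\lambda_2(W)=\Lambda$. The eigenvalues of $W$ are $m(m+1)$, where $m=i\nu+j$ with $i\ge1$ and $j\ge0$.

If $\alpha=\pi$, then $\Lambda=6$. This is impossible, because every triangle is a proper subset of a hemisphere and so has $\lambda_2>6$.

If $\alpha<\pi$, then $\lambda_2(W)$ is simple, with eigenfunction $\cos r\,\sin^\nu r\,\sin\nu\theta$. This function has $k_A\ne0$. On the other hand, take normalized second eigenfunctions of $T_n$ with $k_A=0$, extended by zero. They are bounded in $H^1$, so a subsequence converges in $L^2$ to a second eigenfunction of $W$. Since $b_n,c_n\ge\delta/2$ and $\alpha<\pi$, the triangles $T_n$ contain sectors of a fixed radius at $A$. By \eqref{eq:kA}, the limit has $k_A=0$, a contradiction.
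\end{proof}

The next lemma is the leading term of the asymptotics in \cite{FS,OB}. We allow the apex to move, and in particular to approach an end of the base.

\begin{lemma}\label{lem:thin}
Consider a sequence of Euclidean triangles with vertices $(-p_-,0)$, $(p_+,0)$ and $(0,w)$, where $p_-+p_+=1$ and $0<p_+\le p_-$. Suppose that $w\to0$ and $p_+\to p_*$. Then, for each $k$,
\[
\mu_k:=w^{4/3}\bigl(\lambda_k-\pi^2/w^2\bigr)\longrightarrow\bar\mu_k,\qquad\text{where }\ \bar\mu_1<\bar\mu_2<\cdots .
\]
\end{lemma}

\begin{proof}
Put $\eps=w^{2/3}$, $x=\eps\xi$ and $y=w\eta$. The triangle becomes $\{0<\eta<Y(\xi)\}$, where $Y=1-\eps m$ and $m(\xi)=|\xi|/p_\pm$ for $\pm\xi>0$. The numbers $\mu_k$ are the Dirichlet eigenvalues of the form
\[
Q(f)=\int f_\xi^2+\eps^{-1}\int\bigl(f_\eta^2-\pi^2f^2\bigr).
\]
Let $J=\mathbb R$ if $p_*>0$, and $J=(-\infty,0)$ if $p_*=0$. On $J$, the function $m$ converges to a limit $m_*\ge|\xi|$. Let $\bar\mu_k$ be the Dirichlet eigenvalues of $-d^2/d\xi^2+2\pi^2m_*$ on $J$. They are simple, since the operator is one-dimensional.

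For the upper bound, use the trial functions $g(\xi)\sin(\pi\eta/Y)$ with $g\in C_c^\infty(J)$. On the support of $g$ we have $Y\to1$, $Y'\to0$ and $\eps^{-1}(Y^{-2}-1)\to2m_*$ uniformly. The min-max principle gives $\limsup\mu_k\le\bar\mu_k$.

For the lower bound, apply the Poincar\'e inequality on each vertical segment, together with $Y^{-2}-1\ge2\eps m$. This gives
\begin{equation}\label{eq:lower}
Q(f)\ge\int\bigl(f_\xi^2+2\pi^2mf^2\bigr),\qquad 0\le\int\bigl(f_\eta^2-\pi^2f^2\bigr)\le\eps\,Q(f).
\end{equation}
Extend the first $k$ orthonormal eigenfunctions by zero to the strip $\mathbb R\times(0,1)$. By \eqref{eq:lower} they are bounded in $H^1_0$, and $\int|\xi|f^2$ is bounded. Along a subsequence, they converge weakly in $H^1$ and strongly in $L^2$. By the second inequality in \eqref{eq:lower}, the limits have the form $\sqrt2\,g_j(\xi)\sin\pi\eta$, with orthonormal $g_1,\dots,g_k$. By the first, $g_j$ vanishes for $\xi>0$ when $p_*=0$, so $g_j\in H^1_0(J)$ in both cases. Lower semicontinuity on the span of the $g_j$ and the min-max principle now give $\bar\mu_k\le\liminf\mu_k$.
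\end{proof}

\end{document}
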